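\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\Ht}{\widetilde{\mathcal{H}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{When is the Helton--Howe trace the integral of an index?}
\author{Claude}
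\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider bounded self-adjoint operators $A_1,\ldots,A_{2n}$ whose commutators
belong to the Schatten class $S^n$. For any polynomials $f_1,\ldots,f_{2n}$, the
antisymmetric sum $[f_1(A),\ldots,f_{2n}(A)]$ is of trace class. When $n=1$,
theorems of Helton--Howe and Carey--Pincus express its trace as the integral of
$\dd f_1\wedge\dd f_2$ against an integrable function, called the principal function.
We prove that a principal function exists for every $n\geq 2$, and that its
$L^1$-norm is controlled by the $S^n$-norms of the commutators. In contrast with
the case $n=1$, it takes only integer values. At almost every point $\lambda$,
even in the essential spectrum, it is the signed number of zero modes of the Dirac
operator of $A-\lambda$. Conversely, every integer-valued integrable function with
compact support is a principal function. We also extend the trace formula to
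Lipschitz functions, and identify the spherical means of the principal function
in terms of higher order spectral shift functions.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\H$ is a separable Hilbert space and $S^p$ is the Schatten class of
order $p$. Take bounded self-adjoint operators $A_1,A_2$ on $\H$ with
$[A_1,A_2]\in S^1$. There is a compactly supported real function $g\in L^1(\R^2)$
such that
\begin{equation}\label{HH}
\tr\bigl[f_1(A),f_2(A)\bigr]=\frac{i}{2\pi}\int_{\R^2}g\;\dd f_1\wedge\dd f_2
\end{equation}
for all polynomials $f_1,f_2$. Helton and Howe \cite{HH1} obtained this formula
with a measure, and Carey and Pincus \cite{CP1} showed that the measure is
absolutely continuous. The function $g$ is the \emph{principal function} of the
pair. Off the essential spectrum it is the Fredholm index of $A_1+iA_2-\lambda$.
In general it need not be an integer: every real integrable function with compact
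support occurs.

Formula (\ref{HH}) belongs to one of two families of trace formulas which have
driven the theory of multiple operator integrals. The other family is due to
Krein \cite{Kr} for $n=1$, Koplienko \cite{Ko} for $n=2$, and Potapov, Skripka and
Sukochev \cite{PSS} for $n\geq3$. It says that under a perturbation in $S^n$, the
$n$-th Taylor remainder of an operator function $\varphi$ has trace
$\int\varphi^{(n)}\eta$, for some integrable function $\eta$.

In both families one asks two questions: is the operator of trace class, and is
its trace given by an integrable density? Our starting point is the paper
\cite{CLS} of Coine, Le Merdy and Sukochev, which answers the first question for
triple operator integrals. They show that $\Gamma^{A,B,C}(\phi)$ maps
$S^2\times S^2$ into $S^1$ exactly when
\begin{equation}\label{Fact}
\phi(t_1,t_2,t_3)=\langle a(t_1,t_2),b(t_2,t_3)\rangle
\end{equation}
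almost everywhere, with $a,b$ bounded and Hilbert space valued. This led to an
extension of Koplienko's formula \cite{CLSS}. Triple operator integrals with
values in $S^1$ also extend (\ref{HH}) to a Besov class \cite{AP}; see \cite{Pe}
for recent related estimates. The second question is settled at all orders for
Taylor remainders. Our aim is to settle it at all orders for (\ref{HH}).

The higher order version of the commutator is the antisymmetric sum
$$
[T_1,\ldots,T_{2n}]=\sum_{\sigma\in\mathfrak S_{2n}}\operatorname{sgn}(\sigma)\,
T_{\sigma(1)}\cdots T_{\sigma(2n)},
$$
which is of trace class when all $[T_j,T_k]$ belong to $S^n$. Helton and Howe
\cite{HH2} introduced its trace in 1975 and computed it for pseudodifferential and
Toeplitz operators; see \cite{TWZ} for Bergman spaces. Douglas and Voiculescu
\cite{DV} related it to a Fredholm index for tuples which satisfy the equation of
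a sphere modulo $S^n$. Connes \cite{Co} showed that it comes from a cyclic cocycle.
It follows from these works that for self-adjoint $A_1,\ldots,A_{2n}$ with
commutators in $S^n$, the trace of $[f_1(A),\ldots,f_{2n}(A)]$ is a distribution
applied to the Jacobian of $(f_1,\ldots,f_{2n})$. To the best of our knowledge, it
was not known for any $n\geq2$ whether this distribution is even a measure.

We determine it completely. For $\lambda\in\R^{2n}$, consider the Dirac operator
$$
D_\lambda=\sum_{j=1}^{2n}\gamma_j\otimes(A_j-\lambda_j),
$$
where the $\gamma_j$ are Clifford matrices. Let $N_\lambda^+$ and $N_\lambda^-$ be
its spaces of zero modes of positive and negative chirality (Subsection
\ref{Dirac}). The main result, Theorem \ref{main} in Section \ref{Char}, states
that for $n\geq2$ the function
$$
g_A(\lambda)=\dim N_\lambda^+-\dim N_\lambda^-
$$
is defined almost everywhere, that
$$
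\int_{\R^{2n}}|g_A|\leq C_n\sum_{j<k}\norm{[A_j,A_k]}_n^n,
$$
and that
\begin{equation}\label{Trace}
\tr\bigl[f_1(A),\ldots,f_{2n}(A)\bigr]
=n!\Bigl(\frac{i}{2\pi}\Bigr)^{n}\int_{\R^{2n}}g_A\;
\dd f_1\wedge\cdots\wedge\dd f_{2n}.
\end{equation}
No Fredholm assumption is made, and the essential spectrum may have positive
measure. So the principal function exists in every even dimension, and from
dimension four on it is integer-valued. For pairs, integrality holds only under
extra hypotheses, such as subnormality \cite{CP2}. Theorem \ref{converse} shows that
there is no further constraint on $g_A$. In Section \ref{add} we extend
(\ref{Trace}) to Lipschitz functions, relate $g_A$ to the spectral shift functions
of \cite{Ko,PSS}, and show that the exponent $n$ is optimal.

The proof goes through the first family of trace formulas. We have
$D_\lambda^2=\Delta_\lambda+V$, where $\Delta_\lambda=\sum_j(A_j-\lambda_j)^2$ and
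$V\in S^n$. The supertrace annihilates the first $n$ terms of the Taylor expansion
of $\varphi(\Delta_\lambda+V)$, by the cancellation familiar from local index
theory \cite{BGV}. In Section \ref{Distr} we show that what remains is exactly the
Helton--Howe distribution applied to $\varphi^{(n)}(|x-\lambda|^2)$. For links
between regularized indices and spectral shift functions in other settings, see
\cite{GS,CGK,Fu}. In Section \ref{BS} we prove that, on average over $\lambda$,
the operator $\Delta_\lambda$ obeys the estimates of a Laplacian in dimension $2n$.
Here we adapt the diamagnetic inequality \cite{HSU} and Cwikel's argument
\cite{Cw}, of which abstract versions appear in \cite{LSZ}. In Section \ref{Char} we
read off the principal function from the growth of a regularized determinant at
the bottom of the spectrum.

\bigskip
Some conventions apply everywhere. The integer $n$ is at least $2$. The letter $C$
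denotes a constant which may change from line to line. The norm of $S^p$ is
$\norm{\ }_p$, and $S^\infty$ means the space of all bounded operators. Integrals
of positive operators are taken in the weak sense. We write $\Jac(f)$ for the
Jacobian determinant of $f=(f_1,\ldots,f_{2n})$.

\section{Preliminaries and background}\label{prel}

\subsection{Singular values}

For a compact operator $T$, let $s_1(T)\geq s_2(T)\geq\cdots$ be its singular
values, and let $\nu(\mu,T)$ be the number of those which exceed $\mu>0$. We use the
standard inequalities \cite{Si}
$$
\nu(\mu+\mu',T+T')\leq\nu(\mu,T)+\nu(\mu',T'),\qquad
\nu(\mu\mu',TT')\leq\nu(\mu,T)+\nu(\mu',T'),
$$
and $s_{j+r}(T+T')\leq s_j(T)$ if $\rank T'\leq r$.

The Lieb--Thirring inequality \cite{LT} states that
$\tr(Y^{1/2}XY^{1/2})^n\leq\tr(X^nY^n)$ for positive $X,Y$. Together with H\"older's
inequality, it gives
\begin{equation}\label{LT}
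\norm{X^{1/2}WX^{1/2}}_n^n\leq\norm{X^{1/2}|W|^{1/2}}_{2n}^{2n}\leq\tr\bigl(X^n|W|^n\bigr)
\end{equation}
for any bounded $X\geq0$ and any self-adjoint $W\in S^n$.

\subsection{Dirac operators and zero modes}\label{Dirac}

Call a family of bounded operators \emph{$n$-commuting} if all its commutators
belong to $S^n$. The unital algebra generated by such a family and by $S^n$ is
again $n$-commuting. From now on, $A=(A_1,\ldots,A_{2n})$ is an $n$-commuting tuple
of self-adjoint operators on $\H$.

Fix self-adjoint matrices $\gamma_1,\ldots,\gamma_{2n}$ on $\Sp=\C^{2^n}$ with
$\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$. The self-adjoint unitary
$\gamma=(-i)^n\gamma_1\cdots\gamma_{2n}$ anticommutes with each $\gamma_j$. Let
$\Sp^\pm$ be its eigenspaces, and put $\Ht=\Sp\otimes\H$ and
$\Ht^\pm=\Sp^\pm\otimes\H$. We regard operators on $\Sp$ and on $\H$ as operators on
$\Ht$. The \emph{supertrace} $\str\colon B(\Ht)\to B(\H)$ is the linear map defined by
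$$
\str(c\otimes T)=\tr(\gamma c)\,T.
$$
We have $\str(\gamma_1\cdots\gamma_{2n})=(2i)^n$, and any product of fewer than $2n$
of the $\gamma_j$ has supertrace zero. If $X\in S^1(\Ht)$, then
$\tr\str X=\tr(\gamma X)$.

The operator $D_\lambda$ of the Introduction exchanges $\Ht^+$ and $\Ht^-$. We denote
its restrictions to these spaces by $D_\lambda^\pm$. Its square is
$$
D_\lambda^2=\Delta_\lambda+V,\qquad
\Delta_\lambda=\sum_j(A_j-\lambda_j)^2,\qquad
V=\sum_{j<k}\gamma_j\gamma_k\otimes[A_j,A_k].
$$
The operator $V$ is self-adjoint, commutes with $\gamma$, does not depend on
$\lambda$, and satisfies $\norm{V}_n\leq2\sum_{j<k}\norm{[A_j,A_k]}_n$. Note that
\begin{equation}\label{cancel}
\str(T_0VT_1\cdots VT_r)=0,\qquad 0\leq r<n,\quad T_0,\ldots,T_r\in B(\H).
\end{equation}

Suppose that $\Delta_\lambda$ is injective; we shall see that this holds for almost
every $\lambda$. Then $D_\lambda^\pm$ extends continuously to the completion of
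$\Ht^\pm$ for the norm
$$
\norm{\Delta_\lambda^{1/2}u}=\Bigl(\sum_j\norm{(A_j-\lambda_j)u}^2\Bigr)^{1/2}.
$$
We define $N_\lambda^\pm$ as the kernel of this extension. It contains
$\ker D_\lambda^\pm$, and Proposition \ref{modes} will show that the two spaces
coincide for almost every $\lambda$ if $n\geq3$.

\subsection{Operator-valued forms}\label{Forms}

Let $\Lambda$ be the exterior algebra with generators $\theta_1,\ldots,\theta_{2n}$.
Elements of $\Lambda\otimes B(\H)$ are called forms, and $\tp X$ is the coefficient
of $\theta_1\cdots\theta_{2n}$ in $X$. For $0\leq k\leq n$, put
$\J^k=\Lambda\otimes S^{n/k}$. Then $\J^k\J^l\subset\J^{k+l}$ when $k+l\leq n$. For
$X\in\J^n$, put $\Tr X=\tr\tp X$. If $X\in\J^k$ and $Y\in\J^{n-k}$ have degrees $p$
and $q$, then
\begin{equation}\label{cyc}
\Tr(XY)=(-1)^{pq}\Tr(YX).
\end{equation}

Let $B_1,\ldots,B_{2n}$ belong to an $n$-commuting unital algebra $\A$. Set
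$$
\nabla=\sum_j\theta_jB_j,\qquad
\Omega=\nabla^2=\sum_{j<k}\theta_j\theta_k[B_j,B_k]\in\J^1,
$$
and $\delta X=\nabla X-(-1)^pX\nabla$ for $X$ of degree $p$. Then $\delta$ is a graded
derivation which maps $\Lambda\otimes\A$ into $\J^1$, and
\begin{equation}\label{rules}
\delta\Omega=0,\qquad\delta^2X=[\Omega,X],\qquad
\Tr\delta X=0\ \text{ if }X\in\J^n.
\end{equation}
Since $[B_1,\ldots,B_{2n}]=\tp\nabla^{2n}=\tp\Omega^n$, the antisymmetric sum is of
trace class, and
$$
\tau(B_1,\ldots,B_{2n}):=\tr[B_1,\ldots,B_{2n}]=\Tr\Omega^n.
$$
The form $\tau$ is multilinear and alternating on $\A$. Let
$\alpha=\sum_j\theta_ja_j$ with $a_j\in\A$. Replacing $\nabla$ by $\nabla+s\alpha$ and
differentiating at $s=0$, we obtain
\begin{equation}\label{slot}
\sum_j\tau(B_1,\ldots,B_{j-1},a_j,B_{j+1},\ldots,B_{2n})
=n\Tr(\delta\alpha\,\Omega^{n-1})=n\Tr\delta(\alpha\Omega^{n-1}).
\end{equation}

\section{The Helton--Howe distribution}\label{Distr}

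This section is algebraic. The results of Subsection \ref{Constr} go back to
\cite{HH2,Co}; we give short proofs in the form that we need. In Subsection
\ref{Pass} we connect them to the operators $D_\lambda$.

\subsection{Construction}\label{Constr}

\begin{lemma}\label{Leib}
Let $\A$ be an $n$-commuting unital algebra containing $S^n$.
\begin{itemize}
\item[(1)] The form $\tau$ vanishes if one of its arguments is a scalar or belongs to
$S^n$.
\item[(2)] Fix $B_3,\ldots,B_{2n}\in\A$ and put $\phi(a,b)=\tau(a,b,B_3,\ldots,B_{2n})$.
Then
$$
\phi(ab,c)-\phi(a,bc)+\phi(ca,b)=0,\qquad a,b,c\in\A.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Apply (\ref{slot}) to $\alpha=\theta_ja$. If $a$ is a scalar, then $\delta\alpha=0$. If
$a\in S^n$, then $\alpha\Omega^{n-1}\in\J^n$ and (\ref{rules}) applies. This proves (1).

For (2), define $\nabla,\Omega,\delta$ from the tuple $(0,0,B_3,\ldots,B_{2n})$ and
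write $\Tr'X=\Tr(\theta_1\theta_2X)$. We have
$$
(\theta_1a+\theta_2b+\nabla)^2=\Omega-\theta_1\delta a-\theta_2\delta b+\theta_1\theta_2[a,b].
$$
Raising this to the power $n$ and using (\ref{cyc}), we get
$$
\frac1n\,\phi(a,b)=\Tr'\bigl([a,b]\Omega^{n-1}\bigr)-\psi(a,b),\qquad
\psi(a,b)=\sum_{j+k=n-2}\Tr'\bigl(\delta a\,\Omega^j\,\delta b\,\Omega^k\bigr).
$$
The first term satisfies the required identity, because $[ab,c]-[a,bc]+[ca,b]=0$. By
the Leibniz rule and (\ref{cyc}), $\psi(ab,c)-\psi(a,bc)+\psi(ca,b)$ equals
$$
\sum_{j+k=n-2}\Tr'\Bigl([\Omega^k,a]\,\delta b\,\Omega^j\,\delta c
-\delta a\,[\Omega^j,b]\,\delta c\,\Omega^k
+\delta a\,\Omega^j\,\delta b\,[\Omega^k,c]\Bigr).
$$
Since $[\Omega^j,b]=\sum_{r+s=j-1}\Omega^r\,\delta^2b\,\Omega^s$, and likewise for $a$
and $c$, this is
$$
\sum_{r+s+u=n-3}\Tr'\delta\bigl(\delta a\,\Omega^r\,\delta b\,\Omega^s\,\delta c\,\Omega^u\bigr).
$$
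The sum is empty if $n=2$. Otherwise each form in parentheses belongs to $\J^n$, so
the sum vanishes by (\ref{rules}).
\end{proof}

For a polynomial $f$ on $\R^{2n}$, let $f(A)$ be obtained by substituting $A_j$ for
$x_j$, with any ordering of the factors. Two orderings differ by an element of $S^n$.
By Lemma \ref{Leib} (1), the number
$\tau(f_1,\ldots,f_{2n}):=\tau(f_1(A),\ldots,f_{2n}(A))$ is well defined.

\begin{proposition}\label{ell}
There is a unique compactly supported distribution $\ell$ on $\R^{2n}$ such that
$\tau(f_1,\ldots,f_{2n})=\ell(\Jac(f))$ for all polynomials $f_1,\ldots,f_{2n}$.
\end{proposition}

\begin{proof}
Lemma \ref{Leib} and induction on the degree of $h$ give
$$
\tau(f,h,f_3,\ldots,f_{2n})=\sum_j\tau(f\,\partial_jh,x_j,f_3,\ldots,f_{2n}).
$$
As $\tau$ is alternating, the same holds with $h$ in any position other than the
first. Hence
$$
\tau(f_1,\ldots,f_{2n})=\Theta(f_1\,\dd f_2\wedge\cdots\wedge\dd f_{2n}),
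$$
where $\Theta$ is the linear functional on polynomial $(2n-1)$-forms defined by this
identity when $f_2,\ldots,f_{2n}$ are coordinates. Taking $f_1=1$, we see that $\Theta$
vanishes on exact forms. By the Poincar\'e lemma for polynomial forms, there is a
unique linear functional $\ell$ on polynomials with
$\tau(f_1,\ldots,f_{2n})=\ell(\Jac(f))$.

Let $\zeta\in\C^{2n}\setminus\{0\}$, and choose $j$ with $|\zeta_j|$ maximal. Then
$$
(k+1)\,\zeta_j\,\ell\bigl((\zeta\cdot x)^k\bigr)
=\tau\bigl(A_1,\ldots,(\zeta\cdot A)^{k+1},\ldots,A_{2n}\bigr),
$$
with the power in position $j$. By (\ref{slot}),
$|\tau(A_1,\ldots,a,\ldots,A_{2n})|\leq C\max_l\norm{[A_l,a]}_n$, where $C$ depends on
$A$. So $|\ell((\zeta\cdot x)^k)|\leq C\norm{\zeta\cdot A}^k$. The series
$\Phi(\zeta)=\sum_k\ell((i\zeta\cdot x)^k)/k!$ therefore defines an entire function, and
$$
i\zeta_j\Phi(\zeta)=\tau\bigl(A_1,\ldots,e^{i\zeta\cdot A},\ldots,A_{2n}\bigr).
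$$
With $Z=i\zeta\cdot A$, we have
$[A_l,e^Z]=\int_0^1e^{sZ}[A_l,Z]e^{(1-s)Z}\,\dd s$ and
$\norm{e^{sZ}}\leq e^{s\norm{\operatorname{Im}\zeta\cdot A}}$. Thus
$|\Phi(\zeta)|\leq Ce^{C|\operatorname{Im}\zeta|}$. By the Paley--Wiener--Schwartz
theorem, $\ell$ is given by a compactly supported distribution. Such a distribution
is determined by its values on polynomials.
\end{proof}

\subsection{Passing to Dirac operators}\label{Pass}

In this subsection $\nabla,\Omega,\delta$ are those of the tuple $A$, and $\A$ is the
unital algebra generated by $A$. By (\ref{slot}) and Proposition \ref{ell},
\begin{equation}\label{div}
n\Tr\delta\Bigl(\sum_j\theta_jf_j(A)\,\Omega^{n-1}\Bigr)=\ell\Bigl(\sum_j\partial_jf_j\Bigr).
\end{equation}
Although $[\Omega,b]$ is in general no smaller than $\Omega$, one may move elements
$b\in\A$ across $\Omega$ in such expressions.

\begin{lemma}\label{move}
For any $\alpha\in\Lambda\otimes\A$ of degree one and any $b_1,\ldots,b_{n-1}\in\A$,
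$$
\Tr\delta(\alpha\,\Omega b_1\,\Omega b_2\cdots\Omega b_{n-1})
=\Tr\delta(\alpha\,b_1\cdots b_{n-1}\,\Omega^{n-1}).
$$
\end{lemma}

\begin{proof}
Both sides are defined, because $\delta\Omega=0$ and $\delta$ maps the other factors
into $\J^1$. Moving one element $b$ to the left of one factor $\Omega$ changes the form
by $W=X\,\delta^2b\,Y$. Here $X$ is odd, $Y$ is even, and together they consist of
$\alpha$, of elements of $\A$, and of $n-2$ factors $\Omega$. We have $W=U-\delta Z$, with
$$
Z=X\,\delta b\,Y\in\J^{n-1},\qquad
U=\delta X\,\delta b\,Y+X\,\delta b\,\delta Y\in\J^n.
$$
Hence $\Tr\delta W=\Tr\delta U-\Tr[\Omega,Z]=0$, by (\ref{cyc}) and (\ref{rules}).
\end{proof}

\begin{proposition}\label{key}
For any polynomial $\varphi$ of one variable and any $\lambda\in\R^{2n}$, the operator
$\str\varphi(D_\lambda^2)$ is of trace class, and
$$
\tr\str\varphi(D_\lambda^2)=\frac{(2i)^n}{n!}\,\ell\bigl(\varphi^{(n)}(|x-\lambda|^2)\bigr).
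$$
\end{proposition}

\begin{proof}
After translating $A$, we may assume that $\lambda=0$. Write $D=D_0$ and
$\Delta=\Delta_0$, and let $\varphi(s)=s^m$. By (\ref{cancel}), $\str D^{2m}$ is of trace
class, and it vanishes if $m<n$. Let $m\geq n$.

For any $E\in B(\Ht)$, we have $\str(E\gamma_j)=-\str(\gamma_jE)$. Write $D^{2m}$ as the
average of $DE$ and $ED$, with $E=D^{2m-1}$. This gives
$$
\str D^{2m}=\frac12\sum_j\bigl[A_j,\str\bigl(\gamma_jD(\Delta+V)^{m-1}\bigr)\bigr].
$$
Expand $(\Delta+V)^{m-1}$ into words $w(\Delta,V)$, and let $r$ be the number of letters
$V$ in a word. If $r<n-1$, then $\str(\gamma_jDw)=0$. If $r\geq n$, then
$\str(\gamma_jDw)\in S^1$, so its commutator with $A_j$ has trace zero. If $r=n-1$,
every monomial contains exactly $2n$ Clifford matrices, and so
$$
\str\bigl(\gamma_jD\,w(\Delta,V)\bigr)=(2i)^n\tp\bigl(\theta_j\nabla\,w(\Delta,\Omega)\bigr).
$$
Moreover $\sum_j[A_j,\tp(\theta_jW)]=\tp\delta W$ for every odd form $W$. There are
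$\binom{m-1}{n-1}$ words with $r=n-1$. By Lemma \ref{move},
$$
\tr\str D^{2m}=\frac{(2i)^n}{2}\binom{m-1}{n-1}
\Tr\delta\bigl(\nabla\Delta^{m-n}\Omega^{n-1}\bigr).
$$
The divergence of the vector field $|x|^{2(m-n)}x$ is $2m|x|^{2(m-n)}$. Hence
(\ref{div}) yields $\tr\str D^{2m}=(2i)^n\binom mn\ell(|x|^{2(m-n)})$, as required.
\end{proof}

We normalize $\ell$, and introduce a family of probability densities, by setting
$$
G=\frac{(-2\pi i)^n}{n!}\,\ell,\qquad
\rho_t(x)=\frac{n!}{\pi^n}\,\frac{t^n}{(1+t|x|^2)^{n+1}},\qquad t>0.
$$
Thus (\ref{Trace}) is equivalent to the equality $G=g_A$.

\begin{corollary}\label{resolvent}
For any $t>0$ and $\lambda\in\R^{2n}$, the operator $\str(1+tD_\lambda^2)^{-1}$ is of trace
class, and
$$
g_t(\lambda):=\tr\str(1+tD_\lambda^2)^{-1}=(G*\rho_t)(\lambda).
$$
\end{corollary}

\begin{proof}
Put $R_t=(1+t\Delta_\lambda)^{-1}$. Iterating the resolvent identity $n$ times and using
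(\ref{cancel}), we find
$$
\str(1+tD_\lambda^2)^{-1}=\str\bigl((-tR_tV)^n(1+tD_\lambda^2)^{-1}\bigr).
$$
This is an $S^1$-valued holomorphic function of $t\in\C\setminus(-\infty,-c]$, for some
$c>0$. Its Taylor coefficients at $0$ are $(-1)^m\str D_\lambda^{2m}$. The function
$$
(G*\rho_t)(\lambda)=(-2it)^n\,\ell\bigl((1+t|x-\lambda|^2)^{-n-1}\bigr)
$$
is holomorphic on a domain of the same kind, since $\ell$ has compact support. By
Proposition \ref{key}, it has the same Taylor coefficients at $0$ as $g_t(\lambda)$.
\end{proof}

\section{Birman--Schwinger operators at zero energy}\label{BS}

\subsection{Averaged estimates}

The constants in this subsection do not depend on $A$.

\begin{lemma}\label{heat}
For any $s>0$, we have $\int_{\R^{2n}}e^{-s\Delta_\lambda}\,\dd\lambda\leq(\pi/s)^n$.
Consequently,
\begin{equation}\label{dos}
\int_{\R^{2n}}\bignorm{\mathbf 1_{[0,E]}(\Delta_\lambda)u}^2\,\dd\lambda
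\leq CE^n\norm{u}^2,\qquad E>0,\ u\in\Ht,
\end{equation}
and $\Delta_\lambda$ is injective for almost every $\lambda$.
\end{lemma}

\begin{proof}
By the Lie product formula, $e^{-s\Delta_\lambda}$ is the norm limit of the contractions
$$
\Pi_m(\lambda)=\Bigl(\prod_{j=1}^{2n}e^{-\frac sm(A_j-\lambda_j)^2}\Bigr)^m.
$$
Each factor equals $\mathbb E\,e^{i\xi(A_j-\lambda_j)}$, where $\xi$ is a centered Gaussian
variable of variance $2s/m$. Taking these variables independent, we get
$\Pi_m(\lambda)=\mathbb E[e^{-i\lambda\cdot X}U]$. Here $U$ is a random unitary which does not
depend on $\lambda$, and $X$ is a random vector with
$\mathbb E\,e^{-i\lambda\cdot X}=e^{-s|\lambda|^2}$.

Let $w(\lambda)=e^{-\varepsilon|\lambda|^2}$. Its Fourier transform $\widehat w$ is positive, so
$$
\Bigl\Vert\int w(\lambda)\Pi_m(\lambda)\,\dd\lambda\Bigr\Vert
=\bigl\Vert\mathbb E[\widehat w(X)U]\bigr\Vert\leq\mathbb E\,\widehat w(X)
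=\int w(\lambda)e^{-s|\lambda|^2}\dd\lambda\leq\Bigl(\frac\pi s\Bigr)^n.
$$
Let $m\to\infty$ and then $\varepsilon\to0$ to obtain the first assertion. The choice
$s=1/E$ gives (\ref{dos}). Finally let $E\to0$ in (\ref{dos}), with $u$ running through
an orthonormal basis.
\end{proof}

\begin{lemma}\label{Cwikel}
Let $0<a<n/2$. For almost every $\lambda$, there is a compact operator $Z_a(\lambda)$ on
$\Ht$ such that $\Delta_\lambda^aZ_a(\lambda)=|V|^a$. Moreover
$$
\int_{\R^{2n}}\nu\bigl(\mu,Z_a(\lambda)\bigr)\,\dd\lambda\leq C\mu^{-n/a}\norm{V}_n^n,
\qquad\mu>0.
$$
\end{lemma}

\begin{proof}
For $j,k\in\mathbb Z$, let $p_j=p_j(\lambda)$ and $e_k$ be the spectral projections of
$\Delta_\lambda$ and $|V|$ for the intervals $(2^{j-1},2^j]$ and $(2^{k-1},2^k]$,
respectively. Put $Z_{jk}=\Delta_\lambda^{-a}p_j\,e_k|V|^a$, so that
$\norm{Z_{jk}}\leq2^{a(k-j+1)}$. For $m\in\mathbb Z$, consider
$$
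Z'_m=\sum_{k-j\leq m}Z_{jk},\qquad Z''_m=\sum_{k-j>m}Z_{jk}.
$$
For a fixed value of $k-j$, the operators $Z_{jk}$ have mutually orthogonal ranges, and
so do their adjoints. Hence $Z'_m$ is bounded, with $\norm{Z'_m}\leq c_a2^{am}$.

All the $Z_{jk}$ are mutually orthogonal in $S^2$. By (\ref{dos}),
$\int\norm{p_je_k}_2^2\,\dd\lambda\leq C2^{jn}\rank e_k$. Since $2a<n$, we obtain
$$
\int\norm{Z''_m}_2^2\,\dd\lambda
\leq C\sum_k2^{kn}\rank e_k\sum_{l>m}2^{(2a-n)l}
\leq C2^{(2a-n)m}\norm{V}_n^n.
$$
So for almost every $\lambda$, we have $\sum_jp_j=1$ and $Z''_m\in S^2$ for all $m$. The
operator $Z_a=Z'_m+Z''_m$ does not depend on $m$, and it satisfies
$\Delta_\lambda^aZ_a=|V|^a$. It is compact, since $\norm{Z'_m}\to0$ as $m\to-\infty$.

Given $\mu$, take the largest $m$ with $c_a2^{am}\leq\mu/2$. Then
$\nu(\mu,Z_a)\leq4\mu^{-2}\norm{Z''_m}_2^2$, and the estimate follows by integration.
\end{proof}

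\subsection{Zero modes}

Since $n\geq2$, Lemma \ref{Cwikel} applies to $a=1/2$. Write $V=J|V|$ with
$J=\operatorname{sgn}V$. For almost every $\lambda$, we may define the compact
self-adjoint operator
$$
K_\lambda=Z_{1/2}(\lambda)\,J\,Z_{1/2}(\lambda)^*.
$$
It satisfies
\begin{equation}\label{K}
V=\Delta_\lambda^{1/2}K_\lambda\Delta_\lambda^{1/2},\qquad
D_\lambda^2=\Delta_\lambda^{1/2}(1+K_\lambda)\Delta_\lambda^{1/2}.
\end{equation}
As $\nu(\mu,K_\lambda)\leq2\nu(\sqrt\mu,Z_{1/2}(\lambda))$, we also have
\begin{equation}\label{weak}
\int_{\R^{2n}}\nu(\mu,K_\lambda)\,\dd\lambda\leq C_n\,\mu^{-n}\norm{V}_n^n,\qquad\mu>0.
\end{equation}

\begin{proposition}\label{modes}
The following statements hold for almost every $\lambda$.
\begin{itemize}
\item[(1)] The operator $K_\lambda$ commutes with $\gamma$, and $1+K_\lambda\geq0$. The space
$N_\lambda^\pm$ is isomorphic to $\ker(1+K_\lambda)\cap\Ht^\pm$, hence is finite dimensional.
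\item[(2)] We have $\ker(1+K_\lambda)\subset\ran\Delta_\lambda^\beta$ for every
$0<\beta<1/2$.
\item[(3)] If $n\geq3$, or if $D_\lambda$ is Fredholm, then $N_\lambda^\pm=\ker D_\lambda^\pm$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\lambda$ such that $\Delta=\Delta_\lambda$ is injective and $Z_a=Z_a(\lambda)$ exists for
all rational $a\in(0,n/2)$. Write $K=K_\lambda$. The powers of $\Delta$ are injective, have
dense range and commute with $\gamma$. So (\ref{K}) shows that $K$ commutes with $\gamma$
and that $1+K\geq0$. The operator $\Delta^{1/2}$ extends to a unitary from the completion
of Subsection \ref{Dirac} onto $\Ht^\pm$, and
$$
\norm{D_\lambda u}^2=\bigl\langle(1+K)\Delta^{1/2}u,\Delta^{1/2}u\bigr\rangle.
$$
This proves (1).

Let $a$ be rational, with $1/2<a\leq1$ and $a<n/2$, and put $\beta=a-1/2$. With the
convention $Z_0=1$, the compact operator $T=Z_aJZ_{1-a}^*$ satisfies
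$\Delta^aT\Delta^{1-a}=V$. Comparing with (\ref{K}), we get
$$
\Delta^\beta T=K\Delta^\beta,\qquad T^*\Delta^\beta=\Delta^\beta K.
$$
Thus the injective operator $\Delta^\beta$ maps $\ker(1+T)$ into $\ker(1+K)$, and
$\ker(1+K)$ into $\ker(1+T^*)$. Since $T$ is compact, $\ker(1+T)$ and $\ker(1+T^*)$ have
the same finite dimension. Hence $\ker(1+K)=\Delta^\beta\ker(1+T)$, which gives (2).

If $n\geq3$, we may take $a=1$. Then $\ker(1+K)\subset\ran\Delta^{1/2}$, which means that
every zero mode lies in $\Ht$. If $D_\lambda$ is Fredholm, so is $\Delta=D_\lambda^2-V$.
Being self-adjoint and injective, $\Delta$ is invertible, and the completion is $\Ht^\pm$
itself. This proves (3).
\end{proof}

\section{Characterization of principal functions}\label{Char}

We first express the functions $g_t$ of Corollary \ref{resolvent} through a regularized
determinant. For $\lambda\in\R^{2n}$ and $t\geq0$, put
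$$
R_t=(1+t\Delta_\lambda)^{-1},\qquad K_{\lambda,t}=tR_t^{1/2}VR_t^{1/2}\in S^n.
$$
The operator $K_{\lambda,t}$ is self-adjoint and commutes with $\gamma$. Moreover
\begin{equation}\label{lower}
1+K_{\lambda,t}=R_t^{1/2}(1+tD_\lambda^2)R_t^{1/2}\geq R_t\geq(1+t\norm{\Delta_\lambda})^{-1}.
\end{equation}
We may therefore define
$$
L_t(\lambda)=\tr\bigl(\gamma\,\chi(K_{\lambda,t})\bigr),\qquad\text{where}\quad
\chi(k)=\int_0^k\frac{(-s)^{n-1}}{1+s}\,\dd s,\quad k>-1.
$$
The function $\chi(k)$ is $\log(1+k)$ minus its Taylor polynomial of degree $n-1$. So
$L_t(\lambda)$ is the difference of the values of $\log\det_n(1+K_{\lambda,t})$ on $\Ht^+$
and on $\Ht^-$.

\begin{lemma}\label{det}
We have $L_t(\lambda)=-\int_0^tg_s(\lambda)\,\frac{\dd s}{s}$. Consequently
$-L_t/\log t\to G$ in the sense of distributions, as $t\to\infty$.
\end{lemma}

\begin{proof}
Write $K_t=K_{\lambda,t}$. By (\ref{lower}),
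$(1+tD_\lambda^2)^{-1}=R_t^{1/2}(1+K_t)^{-1}R_t^{1/2}$. Expanding $(1+K_t)^{-1}$ to order $n$
and using (\ref{cancel}), we obtain
$$
g_t(\lambda)=\tr\bigl(\gamma R_t(-K_t)^n(1+K_t)^{-1}\bigr)=-\tr\bigl(\gamma R_tK_t\,\chi'(K_t)\bigr).
$$
The map $t\mapsto K_t$ is of class $C^1$ into $S^n$. Since $t\Delta_\lambda R_t=1-R_t$, we have
$t\,\partial_tK_t=\frac12(R_tK_t+K_tR_t)$. The rule for differentiating a regularized
determinant \cite[Chapter 9]{Si} gives
$$
t\,\partial_tL_t(\lambda)=\tr\bigl(\gamma\,\chi'(K_t)\,t\,\partial_tK_t\bigr)=-g_t(\lambda).
$$
As $L_0=0$, the formula follows.

By Corollary \ref{resolvent}, $g_s=G*\rho_s$. This function is $O(s^n)$ locally uniformly
as $s\to0$, and it tends to $G$ in the sense of distributions as $s\to\infty$. Hence its
logarithmic means tend to $G$ as well.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $n\geq2$. Let $A_1,\ldots,A_{2n}$ be bounded self-adjoint operators on a separable
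Hilbert space, with $[A_j,A_k]\in S^n$ for all $j,k$. Then the spaces $N_\lambda^\pm$ are
finite dimensional for almost every $\lambda\in\R^{2n}$, and the integer-valued function
$g_A(\lambda)=\dim N_\lambda^+-\dim N_\lambda^-$ has the following properties.
\begin{itemize}
\item[(1)] It vanishes almost everywhere outside a compact set, and
$$
\int_{\R^{2n}}|g_A|\leq C_n\sum_{j<k}\norm{[A_j,A_k]}_n^n,
$$
where $C_n$ depends only on $n$.
\item[(2)] For all polynomials $f_1,\ldots,f_{2n}$,
$$
\tr\bigl[f_1(A),\ldots,f_{2n}(A)\bigr]=n!\Bigl(\frac{i}{2\pi}\Bigr)^n
\int_{\R^{2n}}g_A(x)\Jac(f)(x)\,\dd x.
$$
\item[(3)] For almost every $\lambda$, we have
$g_A(\lambda)=\lim_{t\to\infty}\tr\str(1+tD_\lambda^2)^{-1}$.
\item[(4)] The equality $g_A(\lambda)=\dim\ker D_\lambda^+-\dim\ker D_\lambda^-$ holds for
almost every $\lambda$ such that $D_\lambda$ is Fredholm. If $n\geq3$, it holds for almost
every $\lambda\in\R^{2n}$.
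\end{itemize}
\end{theorem}

\begin{proof}
Finite dimensionality and (4) follow from Proposition \ref{modes}. That proposition also
gives $|g_A(\lambda)|\leq\nu(1/2,K_\lambda)$, so the inequality in (1) follows from
(\ref{weak}). We will show that for every ball $B\subset\R^{2n}$,
\begin{equation}\label{goal}
-\frac{L_t}{\log t}\longrightarrow g_A\quad\text{in }L^1(B),\qquad t\to\infty.
\end{equation}
By Lemma \ref{det}, this implies $G=g_A$. In particular $g_A$ has compact support, and (2)
holds. Then (3) follows from Corollary \ref{resolvent}, because $\rho_t$ is a radially
decreasing approximate identity.

Put $C_t=(1-R_t)^{1/2}$. By (\ref{K}), for almost every $\lambda$ we have
\begin{equation}\label{CKC}
K_{\lambda,t}=C_tK_\lambda C_t,\qquad\text{hence}\qquad s_j(K_{\lambda,t})\leq s_j(K_\lambda).
\end{equation}
For such $\lambda$, $C_t\to1$ strongly, so $K_{\lambda,t}\to K_\lambda$ in norm.

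The number $L_t(\lambda)$ is the sum of the values $\pm\chi(k)$ over the eigenvalues $k$ of
$K_{\lambda,t}$ on $\Ht^\pm$. We split it as $L_t=E_t+M_t$, where $E_t$ collects the
eigenvalues $k\geq-1/2$ and $M_t$ the others.

\smallskip\noindent
\underline{The term $E_t$.}
We have $|\chi(k)|\leq2|k|^n$ for $-1/2\leq k\leq1$, and $|\chi(k)|\leq k^{n-1}$ for $k>1$. By
(\ref{CKC}),
$$
|E_t(\lambda)|\leq2\sum_j\min\bigl(s_j(K_{\lambda,t}),1\bigr)^n
+\sum_{s_j(K_\lambda)>1}s_j(K_\lambda)^{n-1}.
$$
The second sum does not depend on $t$. It equals
$$
\nu(1,K_\lambda)+(n-1)\int_1^\infty\mu^{n-2}\nu(\mu,K_\lambda)\,\dd\mu,
$$
so it is integrable by (\ref{weak}).

For the first sum, let $\varepsilon>0$. Write $V=V'+W$, where $V'$ has finite rank $r$ and $W$
is self-adjoint with $\norm{W}_n\leq\varepsilon$. By (\ref{LT}),
$$
\sum_j\min\bigl(s_j(K_{\lambda,t}),1\bigr)^n
\leq r+\norm{tR_t^{1/2}WR_t^{1/2}}_n^n\leq r+\tr\bigl((tR_t)^n|W|^n\bigr).
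$$
By Lemma \ref{heat}, for $t\geq1$ we have
\begin{align*}
\int_B(tR_t)^n\,\dd\lambda
&=\frac1{(n-1)!}\int_0^\infty s^{n-1}e^{-s/t}\int_Be^{-s\Delta_\lambda}\,\dd\lambda\,\dd s\\
&\leq|B|+\pi^n\int_1^\infty e^{-s/t}\,\frac{\dd s}{s}\ \leq\ |B|+\pi^n(1+\log t).
\end{align*}
Therefore $\limsup_t\frac1{\log t}\int_B|E_t|\leq2\pi^n\varepsilon^n$. As $\varepsilon$ is
arbitrary, $E_t/\log t\to0$ in $L^1(B)$.

\smallskip\noindent
\underline{The term $M_t$.}
On $(-1,-1/2)$, the function $\chi(k)-\log(1+k)$ is bounded. By (\ref{CKC}), at most
$\nu(1/2,K_\lambda)$ eigenvalues of $K_{\lambda,t}$ lie in this interval. In view of
(\ref{lower}), there is a constant $C$ such that
$$
\frac{|M_t(\lambda)|}{\log t}\leq C\,\nu(1/2,K_\lambda),\qquad t\geq2,
$$
for almost every $\lambda\in B$. The right-hand side is integrable. By dominated
convergence, it suffices to prove that $-M_t(\lambda)/\log t\to g_A(\lambda)$ for almost every
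$\lambda$.

Fix $\lambda$ as in Proposition \ref{modes}, and fix a sign. Let
$F=\ker(1+K_\lambda)\cap\Ht^\pm$ and $m=\dim F=\dim N_\lambda^\pm$. Let
$k_1(t)\leq k_2(t)\leq\cdots$ be the negative eigenvalues of $K_{\lambda,t}$ on $\Ht^\pm$,
completed by zeros. Since $K_{\lambda,t}\to K_\lambda$ in norm, $k_{m+1}(t)$ has a limit
greater than $-1$. So the indices $j>m$ contribute a bounded amount to $M_t(\lambda)$ as
$t\to\infty$.

We claim that for $j\leq m$,
\begin{equation}\label{rate}
\frac{\log(1+k_j(t))}{\log t}\longrightarrow-1.
\end{equation}
By (\ref{lower}), the lower limit is at least $-1$. For the upper limit, put
$Q=1+K_\lambda$, so that $1+K_{\lambda,t}=R_t+C_tQC_t$. Let $v\in F$. We have $Qv=0$ and
$(1-C_t)^2\leq1-C_t^2=R_t$. Hence
\begin{align*}
\langle(1+K_{\lambda,t})v,v\rangle
&=\langle R_tv,v\rangle+\langle Q(1-C_t)v,(1-C_t)v\rangle\\
&\leq(1+\norm{Q})\langle R_tv,v\rangle.
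\end{align*}
Let $0<\beta<1/2$. By Proposition \ref{modes} (2), $v=\Delta_\lambda^\beta w$ for some $w$. As
$F$ is finite dimensional, $\norm{w}\leq C\norm{v}$ with $C$ independent of $v$. Thus
$$
\langle R_tv,v\rangle\leq\sup_{s\geq0}\frac{s^{2\beta}}{1+ts}\,\norm{w}^2
\leq Ct^{-2\beta}\norm{v}^2.
$$
The min-max principle gives $1+k_m(t)\leq Ct^{-2\beta}$. Letting $\beta\to1/2$, we obtain
(\ref{rate}).

Adding the contributions of the two signs, we find that $-M_t(\lambda)/\log t$ tends to
$\dim N_\lambda^+-\dim N_\lambda^-$. This proves (\ref{goal}).
\end{proof}

We call $g_A$ the \emph{principal function} of $A$. By Proposition \ref{ell}, it is the only
compactly supported integrable function which satisfies (2). The following classical
example is the building block for the converse.

\begin{example}\label{ball}
Let $P$ be the projection onto the nonnegative spectral subspace of the Dirac operator of
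the unit sphere of $\R^{2n}$. On the range of $P$, put $A_j=Px_jP$. The commutators $[P,x_j]$
are pseudodifferential operators of order $-1$ on a closed manifold of dimension $2n-1$. So
they belong to $S^{2n}$, and
$$
[A_j,A_k]=Px_k(1-P)x_jP-Px_j(1-P)x_kP\in S^n.
$$
For $|\lambda|\neq1$, $D_\lambda^+$ is a Toeplitz operator with invertible symbol
$x\mapsto\sum_j(x_j-\lambda_j)\gamma_j|_{\Sp^+}$. This symbol is homotopic to a constant if
$|\lambda|>1$, and it generates the group $K^1$ of the sphere if $|\lambda|<1$ \cite{ABS}. By the
Toeplitz index theorem \cite{BD}, the index of $D_\lambda^+$ is $0$ in the first case and
$\pm1$ in the second. Hence $g_A$ is the indicator function of the unit ball, up to sign.

Replacing $A_1$ by $-A_1$ reverses this sign, by Theorem \ref{main} (2). Now pass to
$c+rA$, with $c\in\R^{2n}$ and $r>0$. We find that for any ball $B$ and either sign,
$\pm\mathbf 1_B$ is the principal function of a tuple whose joint numerical range lies in
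$\overline B$ and for which $\sum_{j<k}\norm{[A_j,A_k]}_n^n=c_n|B|$.
\end{example}

\begin{theorem}\label{converse}
Let $n\geq2$ and let $g$ be a measurable function on $\R^{2n}$. The following are
equivalent.
\begin{itemize}
\item[(i)] The function $g$ is the principal function of an $n$-commuting tuple $A$ of $2n$
bounded self-adjoint operators.
\item[(ii)] Up to a null set, $g$ is integer-valued, integrable and compactly supported.
\end{itemize}
In this case,
$$
C_n^{-1}\norm{g}_{L^1}\leq\inf\Bigl\{\sum_{j<k}\norm{[A_j,A_k]}_n^n\,:\,g_A=g\Bigr\}
\leq3c_n\norm{g}_{L^1}.
$$
\end{theorem}

\begin{proof}
The implication (i) $\Rightarrow$ (ii) and the first inequality are contained in Theorem
\ref{main}.

Assume (ii), and let $B_0$ be an open ball containing the support of $g$. Given a measurable
set $E\subset B_0$ of positive measure, choose an open set $U$ with $E\subset U\subset B_0$ and
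$|U\setminus E|\leq|E|/2$. By Vitali's covering theorem, $U$ is a disjoint union of balls, up
to a null set. We have $\mathbf 1_E=\mathbf 1_U-\mathbf 1_{U\setminus E}$, and we repeat the
construction with $U\setminus E$. This expresses $\mathbf 1_E$ in $L^1$ as a signed sum of
indicators of balls in $B_0$, of total volume at most $3|E|$. Apply this to the sets
$\{g\geq m\}$ and $\{g\leq-m\}$, for $m\geq1$. We obtain
$$
g=\sum_l\pm\mathbf 1_{B_l},\qquad B_l\subset B_0,\qquad\sum_l|B_l|\leq3\norm{g}_{L^1}.
$$
Let $A$ be the direct sum of the corresponding tuples of Example \ref{ball}. It is bounded,
and $\sum_{j<k}\norm{[A_j,A_k]}_n^n\leq3c_n\norm{g}_{L^1}$. Traces add over direct sums, so
$g_A=g$.
\end{proof}

\section{Additional comments}\label{add}

In this last section we relate Theorem \ref{main} to the theory of multiple operator
integrals, and we discuss its hypotheses.

Absolute continuity allows us to go beyond polynomials. We use the following estimate,
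proved in \cite{PS} for one operator and in \cite{KPSS} for several. If
$X=(X_1,\ldots,X_m)$ is a commuting tuple of bounded self-adjoint operators, $Y$ is bounded,
$f$ is Lipschitz on $\R^m$ and $1<p<\infty$, then
\begin{equation}\label{PS}
\norm{[f(X),Y]}_p\leq C_{p,m}\norm{f}_{\rm Lip}\sum_j\norm{[X_j,Y]}_p.
\end{equation}

\begin{corollary}\label{Lip}
Let $n\geq2$.
\begin{itemize}
\item[(1)] Let $A$ be as in Theorem \ref{main}. For any Lipschitz functions
$f_1,\ldots,f_{2n}$ on $\R$, the operators $f_j(A_j)$ are $n$-commuting, and
$$
\tr\bigl[f_1(A_1),\ldots,f_{2n}(A_{2n})\bigr]=n!\Bigl(\frac i{2\pi}\Bigr)^n
\int_{\R^{2n}}g_A(x)\prod_jf_j'(x_j)\,\dd x.
$$
\item[(2)] Let $X_1,\ldots,X_{2n}$ be commuting bounded self-adjoint operators, and let $P$
be an orthogonal projection with $[P,X_j]\in S^{2n}$ for all $j$. Put $T_f=Pf(X)P$ on the
range of $P$, and $A_j=T_{x_j}$. For any Lipschitz functions $f_1,\ldots,f_{2n}$ on
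$\R^{2n}$, the operators $T_{f_j}$ are $n$-commuting, and
$$
\tr\bigl[T_{f_1},\ldots,T_{f_{2n}}\bigr]=n!\Bigl(\frac i{2\pi}\Bigr)^n
\int_{\R^{2n}}g_A(x)\Jac(f)(x)\,\dd x.
$$
\end{itemize}
\end{corollary}

\begin{proof}
In (1), two applications of (\ref{PS}) with $p=n$ bound the commutators in $S^n$ in terms of
the Lipschitz constants. In (2), we have $T_{fh}-T_fT_h=Pf(X)(1-P)h(X)P$, and (\ref{PS}) with
$p=2n$ gives the same kind of bound. It also shows that $T_f-f(A)\in S^n$ when $f$ is a
polynomial. So both formulas hold for polynomials, by Theorem \ref{main} and Lemma
\ref{Leib} (1).

We now replace the polynomials by Lipschitz functions, one at a time. Work on a cube which
contains the spectra and the support of $g_A$. Approximate $f_j$ uniformly on this cube by
polynomials whose gradients are uniformly bounded and converge almost everywhere. The
commutators involving the $j$-th entry stay bounded in $S^n$ and converge in operator norm,
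hence weakly in $S^n$. By (\ref{slot}), the left-hand side is a continuous linear functional
of these commutators, so it converges. The right-hand side converges by dominated
convergence, since $g_A\in L^1$.
\end{proof}

Next we compare the two families of trace formulas from the Introduction. Let $X$ and $W$ be
bounded self-adjoint operators with $W\in S^n$. By \cite{Ko,PSS}, there is a unique compactly
supported $\eta\in L^1(\R)$ such that
$$
\tr\Bigl(\varphi(X+W)-\sum_{k<n}\frac1{k!}\frac{\dd^k}{\dd s^k}\varphi(X+sW)\Big|_{s=0}\Bigr)
=\int_\R\varphi^{(n)}\eta
$$
for all polynomials $\varphi$. Let $\eta_\lambda^\pm$ be this spectral shift function when $X$
and $W$ are the restrictions of $\Delta_\lambda$ and $V$ to $\Ht^\pm$.

\begin{proposition}\label{SSF}
For every $\lambda\in\R^{2n}$ and almost every $s>0$,
$$
\eta_\lambda^+(s)-\eta_\lambda^-(s)=\frac{(-1)^n}{2\pi^n}\,s^{n-1}
\int_{|\omega|=1}g_A(\lambda+\sqrt s\,\omega)\,\dd\omega.
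$$
\end{proposition}

\begin{proof}
By (\ref{cancel}), the Taylor terms of order $k<n$ have supertrace zero. Hence Proposition
\ref{key} and the equality $G=g_A$ give
\begin{equation}\label{radial}
\int_\R\varphi^{(n)}(\eta_\lambda^+-\eta_\lambda^-)=\tr\str\varphi(D_\lambda^2)
=\frac{(-1)^n}{\pi^n}\int_{\R^{2n}}\varphi^{(n)}(|x-\lambda|^2)\,g_A(x)\,\dd x
\end{equation}
for every polynomial $\varphi$. Pass to polar coordinates, and use that a compactly supported
integrable function is determined by its moments.
\end{proof}

\begin{remark}
When $n=2$, the Taylor remainder is the triple operator integral
$\Gamma^{D_\lambda^2,\Delta_\lambda,\Delta_\lambda}(\varphi^{[2]})(V,V)$ of \cite{CLS}, where
$\varphi^{[2]}$ is the second divided difference. Suppose that $\varphi\in C^2(\R)$ has bounded
first and second derivatives, and that $\varphi^{[2]}$ satisfies (\ref{Fact}) everywhere, with
bounded Borel functions $a,b$ valued in a separable Hilbert space. By \cite{CLS,CLSS}, the
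remainder is then of trace class and Koplienko's formula holds. So (\ref{radial}) extends to
all such $\varphi$.
\end{remark}

\begin{example}
The exponent $n$ cannot be increased. Let $A$ be the tuple of Example \ref{ball}, and consider
$\bigoplus_{l\geq1}r_lA$ with $r_l=l^{-1/(2n)}$. Its commutators belong to $S^p$ for every
$p>n$. If $|\lambda|$ differs from $0$ and from all the $r_l$, then $D_\lambda^+$ is Fredholm, and
the modulus of its index is the number of $l$ with $r_l>|\lambda|$. This number is equivalent to
$|\lambda|^{-2n}$ as $\lambda\to0$, so the index is not integrable.
\end{example}

We finally mention three limits of our results. First, the restriction $n\geq2$ enters through
Lemma \ref{Cwikel} with $a=1/2$. This is the threshold at which Cwikel's estimate fails in the
plane, and integrality is indeed false for $n=1$. Second, when $n=2$ we do not know whether
$N_\lambda^\pm$ can be larger than $\ker D_\lambda^\pm$ on a set of positive measure. Third, the
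Toeplitz operators on the Bergman space of the ball of $\C^n$ treated in \cite{HH2,TWZ} have
commutators in $S^p$ only for $p>n$. Their antisymmetric sums are of trace class because of
further cancellations, and they are not covered by Theorem \ref{main}.

\end{document}
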